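# Stationary surfaces with density less than three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a two-dimensional stationary integral varifold without boundary mod 2, in any smooth Riemannian three-manifold, is a branched minimal surface near every point of density less than three. The bound is sharp. In particular, the Isolated Singularities Conjecture holds at punctures of density less than three. The proof compares the area carried by small necks with the separation of the sheets they join, following an idea of Wang and Zhou.

## 1. Introduction

Allard's theorem [All] describes a stationary integral varifold near its points of density one. At density two the local structure has remained open, even for surfaces in $\mathbb R^3$. Shrinking catenoids converge to a double plane, and shrinking Scherk surfaces converge to two transverse planes. Hence the tangent cone does not prevent infinitely many necks from accumulating at a point. The known structure theorems, due to Simon [Si], Becker-Kahn [BK] and Becker-Kahn–Minter–Wickramasekera [BMW] (see also [KMW]), exclude such necks by hypothesis. The almost everywhere regularity announced in [OA] says nothing about a given point, and catenoidal necks have been used to construct singular hypersurfaces [DHLS]. We show that on a surface the necks cannot accumulate at a point of density two.

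**Theorem 1.1.** *Let $V$ be a stationary integral $2$-varifold in a smooth Riemannian three-manifold, and suppose that $V$ is a cycle mod $2$. Near any point $p$ with $0<\Theta(V,p)<3$, the varifold $V$ is one of the following:*

1. *an embedded minimal disc;*
2. *the sum of two embedded minimal discs, possibly equal;*
3. *a minimal disc which is immersed except for a branch point of density two at $p$.*

Here $V$ is a *cycle mod 2* if the flat chain obtained by reducing its multiplicities mod 2 has no boundary. This holds for properly immersed minimal surfaces and passes to varifold limits [Wh]. Both hypotheses are needed. A triple junction has density $3/2$. The sum of two generic triple junctions with a common axis is a cycle mod 2 of density three.

The method comes from the area-and-separation estimate of Wang–Zhou [WZ]. For two sheets joined by at most two necks, they control the separation by following averages of the height function through all scales, as in Colding–Minicozzi [CM]. They then show that the area of the necks dominates every error caused by that separation. Here the number of necks is not bounded, so we seek estimates that can be summed over all of them. Along a crossing, the necks carry an energy of first order in their size, which dominates the errors. Near a double plane we need the opposite comparison: their area is negligible against the energy of the separation they create.

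The Isolated Singularities Conjecture goes back to Gulliver–Lawson [GL]; see [MW] for the Riemannian formulation. It asserts that a properly embedded minimal surface in a punctured ball extends smoothly across the puncture. It is known under stability [GL], finite topology [CS], or a bound $|A|\le C/r$ [MPR]. We settle the first open density without any such assumption. Densities of three and more remain open.

**Corollary 1.2.** *Let $\Sigma$ be a properly embedded minimal surface in a punctured ball $B\setminus\{p\}$ of a Riemannian three-manifold. If $\lim_{r\to0}\operatorname{Area}(\Sigma\cap B_r(p))/\pi r^2<3$, then $\Sigma$ extends smoothly across $p$.*

The corresponding problem at infinity was recently solved by Bi [Bi], after work of Meeks–Wolf [MW]. A connected properly embedded minimal surface in $\mathbb R^3$ with density two at infinity is a catenoid or a Scherk surface. That theorem identifies the possible necks but does not limit their number near a point, and we do not use it. Theorem 1.1 also gives a compactness statement with no bound on genus or index.

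**Corollary 1.3.** *In the unit round $S^3$, a varifold limit of closed minimal surfaces which has mass less than $12\pi$ is a closed branched minimal surface, possibly disconnected.*

*Proof.* By monotonicity for the cone over the limit, all densities are less than three. Apply Theorem 1.1. ∎

### Idea of the proof

Suppose that $\Theta(V,p)=2$. We first show that $V$ is either a double disc or has only finite order of contact with minimal discs at $p$. We use a Carleman inequality, whose main error term is the area of the necks. A neck of radius $r$ has area about $r^2$, but creates energy about $r^2|\log r|$ in every horizontal direction. So the error can be absorbed; see Proposition 4.1.

It follows that at all small scales $V$ looks like the graphs of $\pm\lambda\operatorname{Re}\zeta^\alpha$. Forces cannot balance on a neck away from the nodal rays, so all necks lie in chains along these rays. Each chain has a *tension* $T$, comparable to $\lambda^2$ times its width. We prove that $T/\lambda$ is almost constant along the ray. Since this quantity must decay at least linearly towards $p$, it vanishes, and the sheets simply cross.

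### Outline

Section 2 studies blow-ups at a double plane. Section 3 proves the main results, assuming two key theorems, which are established in Sections 4 and 5. Appendix A lists first variation formulas. Appendix B treats entire varifolds with zero tension.

## 2. Blowing-up analysis

All varifolds are two-dimensional, integral and stationary. We use monotonicity, the constancy theorem and Allard's compactness and regularity theorems without comment, and we pass to subsequences freely. A *cross* is the sum of two transverse planes.

**Lemma 2.1.** *A cone in $\mathbb R^3$ which is a cycle mod $2$ and has density in $(0,3)$ is a plane, a double plane or a cross.*

*Proof.* Its link is a geodesic net with integer multiplicities [AA]. The number of edges at a vertex, counted with multiplicity, is even and less than six. Two or four coplanar unit vectors with zero sum are opposite in pairs. Thus the link is a sum of great circles. ∎

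A *Fermi chart* consists of the signed distance $z$ to an embedded disc $\Gamma$ and an isothermal coordinate $\zeta=x+iy$ on $\Gamma$, extended along normal geodesics. The metric of $\Gamma$ is $e^{2\phi}|d\zeta|^2$, normalized by $\phi(0)=0$, and $H$ is its mean curvature. The chart is *minimal* if $H=0$. It has *size* $\kappa$ if $|D^jg|\le\kappa^j$ for $1\le j\le10$.

Let $\Pi(\zeta,z)=\zeta$, and let $D_r(\zeta)$ denote a disc in $\mathbb C$. We assume that $\Pi$ is proper on $\operatorname{spt}V$, and write $\int_U\cdot\,dV$ for an integral over $\Pi^{-1}U$. If $N$ is the unit normal of $V$ and $\nabla$ is the tangential gradient, put
$$q=|\nabla z|^2,\qquad \nu=e^{-\phi}\langle N,\partial_x-i\partial_y\rangle .$$
Let $n(\zeta)$ count the points of $V$ over $\zeta$ with multiplicity. The error measure
$$\mathfrak e=|n-2|\,dx\,dy+\Pi_\#\big((q^2+\kappa^2z^2+|Hz|)V\big)$$
contains the area of the necks. We call $V$ *two-sheeted* over $D_r$ if its mass over $D_r$ is at most $10|D_r|$ and its mass over $D_{r/2}$ lies between $\frac74|D_{r/2}|$ and $\frac94|D_{r/2}|$.

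**Lemma 2.2.** *There is $\delta_0>0$ with the following property, in any coordinates in which the metric is $\delta_0$-close to the Euclidean one in $C^2$. Let $V$ be two-sheeted over $D_2$, with $\int_{D_2}q\,dV\le\delta_0$.*

1. *If $\zeta\in D_1$, $r\le\frac12$, and $\int_{D_s(\zeta)}q\,dV\le\delta_0s^2$ for $r<s\le\frac12$, then $V$ is two-sheeted over $D_r(\zeta)$.*
2. *$\int_{D_1}|n-2|\le C\int_{D_2}q^2\,dV$.*

*Proof.* Consider a sequence with bounded mass over a disc, with $\int q\to0$, and with metrics tending to the Euclidean one. Over a smaller disc, the supports are covered by boundedly many unit balls. After vertical translations each piece converges to a varifold with $q=0$, that is, to a sum of horizontal discs. So all mass ratios tend to the same integer. Part (1) follows by repeatedly halving the radius.

If the bound in (1) holds for all $s$, then $n(\zeta)=2$ for almost every such $\zeta$, by the area formula. For any other $\zeta$, let $r$ be the supremum of the radii where the bound fails. The mass over $D_{5r}(\zeta)$ is at most $Cr^2$. By Cauchy–Schwarz, $\int_{D_r(\zeta)}q^2\,dV\ge cr^2$. Vitali's covering lemma gives (2). ∎

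Fix a radial bump function $\psi\ge0$, supported in $D_1$ and positive on $D_{3/4}$, with integral one. Write $\psi_r=r^{-2}\psi(\cdot/r)$. Define the mean height $h_V$ by
$$\int\big(z-h_V(\zeta)\big)\,\psi(\Pi-\zeta)\,e^{-2\phi}\,dV=0 .\tag{2.1}$$

**Proposition 2.3.** *Let $V_k$ be two-sheeted over $D_8$, with $\int q\,dV_k\le C\epsilon_k^2$. Suppose that $\epsilon_k,\kappa_k\to0$ and $\kappa_k\sup|z|+\sup|H|=o(\epsilon_k)$.*

1. *If $p_k\in\operatorname{spt}V_k$ lies over $D_2$, then $\epsilon_k^{-1}(V_k-p_k)$ converges to $\{z=0\}$ or to $\{z=0\}+\{z=c\}$. In the second case, $h_{V_k}(\Pi p_k)=z(p_k)+\epsilon_kc/2+o(\epsilon_k)$.*
2. *$\int_{D_1}q^2\,dV_k=o(\epsilon_k^2)$.*

*Proof.* We drop the index $k$.

(1) By Lemma 2.2, the limit has quadratic mass growth in cylinders. It also has $\int q<\infty$. Testing $\Delta z=0$ with a logarithmic cutoff times a truncation of $z$ gives $q=0$. So the limit consists of one or two horizontal planes.

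Suppose that there are two. Assume $\Pi p=0$, and let $z_0=z(p)$. For fixed large $K$, the two planes account for all of $V$ over $D_{K\epsilon}$. Doubling the radius and using the compactness argument of Lemma 2.2, we get $|z-z_0|\le r$ over $D_r$ for $K\epsilon\le r\le5$.

Let $c(r)=\int(z-z_0)\psi_re^{-2\phi}\,dV$. Write $\psi_r-\psi_{2r}=\Delta f$, with $f$ supported in $D_{2r}$ and $|D^jf|\le Cr^{-j}$. Green's identity $\int(z-z_0)\Delta_Vf=\int f\Delta_Vz$, together with (A.1) and (A.2), gives
$$|c(r)-c(2r)|\le C\epsilon^2/r+o(\epsilon)\,r .$$
Moreover $c(r)=\epsilon(c+o(1))$ for $r$ comparable to $K\epsilon$. Sum over dyadic $r\le1$, and then let $K\to\infty$.

(2) Fix $\delta>0$, and put $f=z-h_V$. At points where $q\ge\delta$, Allard's theorem forces the limit in (1) to be a double plane. So $f=o(\epsilon)$ uniformly on $\{q\ge\delta\}$ over $D_1$. We may assume that this set is nonempty. Then $z$ has bounded oscillation over $D_4$.

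Differentiate (2.1), and use the first variation to move one derivative from $\psi$ to $z$. This gives $|Dh_V|+|D^2h_V|\le C\epsilon$ on $D_2$. Hence $\int_{D_2}(|\nabla f|+|\Delta_Vf|)\,dV\le C\epsilon$. Testing with a cutoff times the truncation of $f$ at $\pm t\epsilon$, we obtain
$$\int_{D_1}1_{\{|f|<t\epsilon\}}|\nabla f|^2\,dV\le Ct\epsilon^2 .\tag{2.2}$$
Since $t$ is arbitrary, $\{q\ge\delta\}$ has mass $o(\epsilon^2)$. Elsewhere $q^2\le\delta q$. ∎

For the rest of this section, $V_k$ is two-sheeted over a disc, in minimal charts of size $\kappa_k\to0$, and $|z|\le C\epsilon_k\to0$. By (A.5), Proposition 2.3 applies locally. By Green's identity, $\Pi_\#(zV_k)/2\epsilon_k$ converges to a harmonic function $h$. Replacing $\Gamma$ by the minimal graph with boundary values $\epsilon_kh$ over a slightly smaller disc, we arrange that $h=0$. We call the charts so obtained *centered*.

**Proposition 2.4** (Limits at a double plane). *In centered charts there is a locally Lipschitz subharmonic function $w\ge0$ with the following properties on compact subsets.*

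1. *Outside a set of vanishing area, $V_k$ consists of two graphs $z=\pm\epsilon_k(w+o(1))$. On the whole support, $|z|\le\epsilon_k(w+o(1))$.*
2. *As measures, $\epsilon_k^{-2}\Pi_\#(\nu^2V_k)\to8(\partial w)^2$ and $\epsilon_k^{-2}\Pi_\#(qV_k)\to\Delta w^2$.*
3. *$(\partial w)^2$ is holomorphic.*

*Proof.* Fix $c>0$. Since $h_{V_k}=o(\epsilon)$, Proposition 2.3(1) and Allard's theorem show that $V\cap\{\pm z>c\epsilon/2\}$ are graphs of slope $o(1)$. Over each point of their domains, $V$ has exactly two points, whose heights have sum $o(\epsilon)$.

On these graphs put $v^\pm=\max\{(\pm z+z^2)/\epsilon,\,c\}$, and extend $v^\pm$ by $c$ to the whole disc. By (A.1), $\Delta_V(\pm z+z^2)\ge-C\kappa\epsilon$. Therefore
$$\mu^\pm:=\operatorname{div}(A^\pm Dv^\pm)+C\kappa\ge0,\qquad |A^\pm-I|\le C(\kappa+\epsilon^2|Dv^\pm|^2)=o(1),\tag{2.3}$$
where $A^\pm$ comes from the induced metric.

Now let $c\to0$ slowly. The functions $v^\pm$ are bounded in $H^1$ and have a common subharmonic weak limit $w$. By (2.3), they become subharmonic after corrections which tend to zero in $H^1$. We use Delort's theorem [De, Théorème 1.2.1]: if subharmonic functions $v_k$ on a planar domain converge to $w$ weakly in $H^1_{loc}$, then $(\partial v_k)^2\to(\partial w)^2$ as distributions. By (2.2), the region $|z|\le2c\epsilon$ contributes $o(\epsilon^2)$ to $\int q$. This proves the first limit in (2). The second follows from $\Delta_Vz^2=2q+2z\Delta_Vz$.

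Lemma 2.2 and Proposition 2.3 give $\mathfrak e=o(\epsilon^2)$, so (A.4) yields (3). In particular $w$ is locally Lipschitz. The upper bound in (1) follows from the local maximum principle for (2.3). ∎

The next result expresses that the horizontal force on a neck must vanish; compare Traizet [Tr].

**Proposition 2.5.** *Suppose also that $\kappa_k\le\epsilon_k^\gamma$ for some $\gamma>0$. Let $w$ be positive and harmonic near $\zeta_*$, with $\partial w(\zeta_*)\ne0$. Then, for large $k$, $V_k$ is the sum of two smooth graphs $z=\pm\epsilon_k(w+o(1))$ over a fixed neighborhood of $\zeta_*$.*

*Proof.* Take a small disc $D$ about $\zeta_*$, and fix $c<\frac14\min_Dw$ in (2.3). Then $\mu=\mu^++\mu^-\to0$ on $D$. Call a quantity *negligible* if it is bounded by a positive power of $\epsilon$.

For each sign, $\Delta v=\mu^\pm-C\kappa+\operatorname{div}R$, where $R=(I-A)Dv$. Here
$$|R|\le C\kappa|Dv|+o(1)\min\{\epsilon|Dv|^2,\ \epsilon^{1/3}|Dv|^{4/3}\}.$$
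So the logarithmic potential of $\operatorname{div}(R1_D)-C\kappa1_D$ is negligible in $W^{1,3/2}$, and its mean over any disc of radius $\epsilon$ is $o(1)$. The function $v$ is the sum of this potential, the potential of $\mu^\pm|_D$, and a harmonic function converging to $w$.

It suffices to exclude points $\zeta_k\to\zeta_*$ at which $v^+=c$ or $v^-=c$. Suppose that they exist. Center all discs at $\zeta_k$, and let $m(s)=\mu(D_s)$. Since $\epsilon|Dv|=o(1)$, the relevant $v$ is at most $2c$ on $D_\epsilon$. The representation of $v$ then gives, for a fixed small $s_0$,
$$\int_\epsilon^{s_0}m(s)\,\frac{ds}s\ge c .$$
Hence there is a first $s=8^{-i}s_0$ with $m(s/8)\ge8^{-3}m(s)$. For this $s$,
$$m(t)=o(t^3)\ \text{ for } t\ge s,\qquad m:=m(s)\ge\frac{c}{2|\log\epsilon|}.$$
In particular, negligible quantities are smaller than all powers of $m$ and $s$.

Absorb the potential of $\mu^\pm|_{D\setminus D_s}$ into the harmonic part. On $D_{s/2}$ we get $v=P-f$, where $P$ is harmonic, $P=w+o(1)$ in $C^1$, and
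$$\int_{D_{s/2}}\big(s^{-2}|f|+s^{-1}|Df|\big)\le Cm .$$
Let $f_t$ be the truncation of $f$ at $\pm t$, where $t\ge m$. Test (2.3) with a cutoff times $f_t$. Since $A-I$ is negligible in $L^2$, we obtain
$$\int_{D_{s/4}}\big(|Df_t|^2+s^{-2}f_t^2\big)\le Ctm .$$
Choose a circle of radius in $(s/8,s/4)$ on which, for both signs, $\oint|R|$ is negligible and $s\oint(|Df_t|^2+s^{-2}f_t^2)\le Ctm$. On this circle $f_t^2\le Ctm$. Taking $t$ to be a large fixed multiple of $m$, we conclude that $|f|<t$ there and that $\oint|Df|^2\le Cm^2/s$.

Thus $V$ consists of exactly two graphs near the circle. Let $X$ in (A.4) tend to the indicator function of the enclosed disc. This gives
$$\sum_\pm\oint(\partial v^\pm)^2\,d\zeta=O(m^2/s).$$
On the other hand, $(\partial v)^2=2\partial P\,\partial v-(\partial P)^2+(\partial f)^2$. By Stokes' theorem, the same sum equals
$$i\sum_\pm\int\partial P^\pm\,d\mu^\pm+O(m^2/s),$$
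with integrals over the enclosed disc. As $\partial P^\pm$ is close to $\partial w(\zeta_*)\ne0$, we find $8^{-3}m\le m(s/8)\le Cm^2/s$. This contradicts $m=o(s^3)$. ∎

## 3. Proof of the main theorem

By Lemma 2.1 and Allard's theorem, we may assume that $\Theta(V,p)=2$. Use normal coordinates at $p=0$. Consider all minimal graphs with gradient at most one over a planar disc of radius $s$ centered at $0$. Let $E(s)$ be the infimum, over these graphs, of the largest vertical distance from a point of $\operatorname{spt}V\cap B_s$ to the graph. Then $E$ is nondecreasing and $E(s)\le Cs$.

The first key result is proved in Section 4.

**Theorem 3.1.** *If $E(s)=O(s^N)$ for every $N$, then near $p$ the varifold $V$ is a minimal disc with multiplicity two.*

In the other case, the shape of $V$ is determined at all small scales.

**Proposition 3.2.** *Suppose that $V$ is not a double disc near $p$. Then there are $\alpha\in\{1,\frac32,2,\dots\}$ and $\gamma>0$ with the following property. For each small $s$, the metric $s^{-2}g$ has a minimal chart over $D_2$ of size $\kappa$, and there is $\lambda\in(0,1]$, such that as $s\to0$:*

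1. *$\kappa\to0$ and $\kappa\le\lambda^\gamma$; moreover $\lambda\to0$ if $\alpha>1$.*
2. *$\operatorname{spt}V$ lies within vertical distance $o(\lambda)$ of $\{|z|=\lambda|\operatorname{Re}\zeta^\alpha|\}$.*
3. *Over any compact set disjoint from the rays $\{\operatorname{Re}\zeta^\alpha=0\}$, $V$ is eventually the sum of two smooth graphs, one near each branch.*

*Proof.* It suffices to treat a subsequence of any sequence $s_k\to0$.

*Step 1.* Suppose that $E(ts_k)\le Ct^NE(s_k)$ for each $t\ge1$ and large $k$. Let $W(t)=\lim E(ts_k)/E(s_k)$. If the tangent cone along $s_k$ is a cross, then $W(t)\asymp t$.

If the cone is a double plane, apply Proposition 2.4 on larger and larger discs, with $\epsilon_k=E(s_k)/s_k$. We obtain a function $w$ on $\mathbb C$ with $W(t)\asymp\max_{D_t}w$. By Caccioppoli's inequality, $(\partial w)^2$ is a polynomial $\sum a_j\zeta^j$ of degree at most $2N-2$, and
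$$W(t)\asymp w(0)+\sum_j|a_j|^{1/2}t^{1+j/2}.\tag{3.1}$$
The implied constants depend only on $N$. So in both cases there is $K=K(N)$ such that
$$K^{-\beta}W(K)+K^\beta W(1/K)\ge5W(1)\qquad\text{for all }\beta\in\tfrac14+\tfrac12\mathbb Z .\tag{3.2}$$

*Step 2.* For such $\beta$, put $b_j(\beta)=K^{j\beta}E(K^{-j})$. By Theorem 3.1, there is a least $\beta$, written $\alpha+\frac14$, for which $s^{-\beta}E(s)$ does not tend to zero. Clearly $\alpha\ge1$.

Take $N=\alpha+\frac54$. The sequence $b_j(N)$ is unbounded. At a large index where it exceeds all its earlier values, Step 1 gives $b_{j-1}+b_{j+1}\ge4b_j$. Thus $b_j(N)$ increases from then on, and Step 1 applies to every sequence $s_k\to0$.

Consequently $b_{j-1}(\beta)+b_{j+1}(\beta)\ge4b_j(\beta)$ for each $\beta$ and large $j$. Such a sequence eventually decreases to zero or increases to infinity. Applying this with $\beta=\alpha\mp\frac14$, we get
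$$W(t)\le Ct^{\alpha-1/4}\quad(t\le1),\qquad W(t)\le Ct^{\alpha+1/4}\quad(t\ge1).$$

*Step 3.* A cross can therefore occur only if $\alpha=1$. In that case the conclusions hold in the chart of a minimal disc close to its bisecting plane.

For a double plane, (3.1) gives $w(0)=0$ and $(\partial w)^2=a\zeta^{2\alpha-2}$ with $a\neq0$. After a rotation, $w$ is locally a convex function of $\operatorname{Re}\zeta^\alpha$ whose slope has constant absolute value. It is nonnegative and vanishes on the rays. Hence it is a multiple of $|\operatorname{Re}\zeta^\alpha|$. Propositions 2.4 and 2.5 complete the proof, once we have checked that $\kappa_k\le\epsilon_k^\gamma$.

Let $\epsilon(s)=E(s)/s$, and let $sF(s)$ be the least width of a slab containing $\operatorname{spt}V\cap B_s$. Interior estimates for a nearly optimal graph give $\kappa\le C(F+\epsilon+s)^{1/10}$, with the right side evaluated at a fixed multiple of $s$. They also give, for large $L$,
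$$F(s/L)\le CL^{-1}F(s)+C_L(\epsilon(s)+s).$$
By Step 2, $\epsilon(s)\ge cs^{\alpha-3/4}$. If $\alpha>1$, then $\epsilon(s)\le Cs^{1/4}$, and iteration gives $F(s)\le Cs^{1/4}$. If $\alpha=1$, then $\epsilon(ts)\le Ct^{1/4}\epsilon(s)$ for $t\ge1$, and iteration gives $F\le C\epsilon$. The required bound follows in both cases. ∎

The second key result is proved in Section 5.

**Theorem 3.3.** *In Proposition 3.2, let $\zeta_0$ be the unit point of one of the rays. For all small $s$, over a fixed neighborhood of $\zeta_0$, the varifold $V$ is the sum of two minimal graphs which cross transversally.*

*Proof of Theorem 1.1.* Suppose that $V$ is not a double disc near $p$. By Proposition 3.2 and Theorem 3.3, $V$ is a smooth immersed surface in a punctured ball. At each scale its two sheets are $C^1$-close to the model. Hence the distance $r$ to $p$ satisfies $|\nabla r|\ge\frac12$, and its level curves have length at most $Cr$.

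The surface is therefore a union of one or two annuli, each conformal to a punctured disc. A harmonic map of finite energy extends smoothly across a puncture [SU]. We obtain one or two possibly branched minimal discs, whose densities at $p$ have sum two. ∎

*Proof of Corollary 1.2.* In the monotonicity formula for $\Sigma\setminus B_\delta(p)$, the inner boundary term has the favorable sign. So the area in $B_r(p)$ is at most $Cr^2$, and $\Sigma$ is stationary across $p$. It is a cycle mod 2, since it meets suitable small spheres in short curves.

Suppose that the density is two. Then either $\Sigma$ has multiplicity two near $p$, or it has transverse self-intersections by Theorem 3.3. Both are impossible. By Lemma 2.1, the density is zero or one, and Allard's theorem applies. ∎

## 4. Lower bounds for the separation

### 4.1. The area of the necks

Up to higher order terms, $q=\operatorname{Re}\nu^2+2(\operatorname{Im}\nu)^2$. Thus the function $F$ below needs to control only the tilt in one direction.

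**Proposition 4.1.** *For each $\eta>0$ there is $\delta_1>0$ with the following property. Let $V$ be two-sheeted over $D_4$ in a chart of size $\kappa\le\delta_1$. Assume that $|z|\le\Lambda\le\delta_1$ and $\|H\|_{C^1}\le\kappa^2\Lambda$. If $F\ge0$ and $q\le2\operatorname{Re}\nu^2+F+\Lambda^2$ on $V$, then*
$$\mathfrak e(D_1)\le\eta\Big(\int_{D_4}F\,dV+\mathfrak e(D_4)\Big)+C(\Lambda^2+\kappa^2)\Lambda^2 .$$

*Proof.* Put $S=\int_{D_4}F\,dV+\mathfrak e(D_4)+\kappa^2\Lambda^2$. For $\zeta\in D_{5/2}$ let
$$\mathcal M(\zeta)=\sup_{r\le1/4}r^{-2}\int_{D_r(\zeta)}q\,dV .$$
By (A.5), $\int_{D_{7/2}}q\,dV\le C\Lambda^2$.

Integrate (A.3) with $X$ equal to a fixed cutoff times a translate of $\psi_r*\frac1{\pi\zeta}$. Up to $O(\Lambda^2)$, this expresses the $\psi_r$-average of $\Pi_\#(\operatorname{Re}\nu^2\,V)$ through fixed measures of total mass at most $CS$. The operators involved are truncated Calderón–Zygmund integrals, averages and Riesz potentials. Their maximal versions are of weak type $(1,1)$. Also $\Pi_\#V\le C\,dx\,dy+C\mathfrak e$. The hypothesis on $q$ now yields
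$$|\{\mathcal M>t\}|\le CS/t\qquad\text{for }t\ge C\Lambda^2 .\tag{4.1}$$

Fix a small $\delta$, and take $\delta_1$ much smaller. Over $\{\mathcal M\le\delta\}$, both $q$ and the density of $\Pi_\#(qV)$ are at most $C\mathcal M$ almost everywhere. By (4.1), this set contributes at most $C\Lambda^4+C\delta S$ to $\int_{D_2}q^2\,dV$.

For each remaining $\zeta\in D_2$, take the largest $r$ with $\int_{D_r(\zeta)}q\,dV\ge\delta r^2$. Then $r\le C\Lambda/\sqrt\delta$. By Lemma 2.2, $V$ is two-sheeted over $D_{40r}(\zeta)$, where $\int q\,dV\le C\delta r^2$. After rescaling, Proposition 2.3(2) gives
$$\int_{D_{5r}(\zeta)}q^2\,dV\le\eta'\delta r^2,$$
where $\eta'$ is as small as we wish.

Choose a disjoint Vitali subfamily of the discs $D_r(\zeta)$. They lie in $\{\mathcal M>\delta/5\}$, so $\sum r^2\le CS/\delta$ by (4.1). Altogether,
$$\int_{D_2}q^2\,dV\le C\Lambda^4+C(\delta+\eta')S .$$
Lemma 2.2(2) completes the proof. ∎

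### 4.2. Central discs

The hypothesis of Theorem 3.1 does not provide a single minimal disc with infinite order of contact. We replace it by a simple center manifold, in the spirit of Almgren and of De Lellis–Spadaro [DS].

**Lemma 4.2.** *Let $V$ be two-sheeted over $D_4$ in a minimal chart of small size, with $|z|\le\epsilon$ small. Then there is a minimal graph over $D_{3/2}$, of height at most $C\epsilon$, whose signed distance $z'$ satisfies*
$$\Big|\int z'f\,dV\Big|\le C\epsilon^2\|f\|_{C^1}$$
*for all $f$ supported over $D_1$. Two graphs with these properties differ by $O(\epsilon^2)$, with derivatives, in the interior of their common region.*

*Proof.* By Lemma 2.2, $\Pi_\#V$ differs from twice the area measure of $\Gamma$ by a measure of mass $O(\epsilon^2)$. Let $L$ be the Jacobi operator of $\Gamma$. By (A.1), (A.2) and Green's identity,
$$\Big|\int z\,Lu\,dV\Big|\le C\epsilon^2\|u\|_{C^2}\qquad\text{for }u\in C^2_c(D_3).$$
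Given $f\in C^1_c(D_2)$, take for $u$ a cutoff times the Dirichlet solution of $Lu=f$ on $D_3$. The terms involving derivatives of the cutoff show that
$$\int zf\,dV=2\int_\Gamma hf+O(\epsilon^2\|f\|_{C^1}),$$
where $Lh=0$ and $|h|\le C\epsilon$ on $D_2$. The minimal graph with boundary values $h$ equals $h+O(\epsilon^2)$, and it has the required property.

The difference of two such graphs is $O(\epsilon^2)$ in the dual of $C^1$. It solves a linear elliptic equation with smooth bounded coefficients, so interior estimates apply. ∎

### 4.3. A Carleman inequality

*Proof of Theorem 3.1.* Nearly optimal graphs at scales $s$ and $s/2$ differ by $O(s^N)$, with derivatives, for every $N$. Gluing them gives a smooth graph $\Gamma_{-1}$ which has infinite order of contact with $V$ at $p$.

Fix a large $\tau_0$. Put $\tau_j=2^j\tau_0$, $R_0=\frac12$ and $R_{j+1}=R_j(1-2\tau_j^{-1/2})$, so that $R_j\ge\frac14$. We construct graphs $\Gamma_j$ through $p$ with $\|\Gamma_j-\Gamma_{j-1}\|_{C^{12}}\le C\tau_j^{-6}$. Let $r=|\zeta|$ in their Fermi charts. Normalized isothermal coordinates depend smoothly on the metric. So $r$ changes at step $j$ by a factor $1+O(\tau_j^{-1})$, for which the definition of $R_{j+1}$ leaves room. The induction hypothesis is the following.

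$(*)_j$ *About each point with $0<r\le R_j$, over the disc of radius $100\rho$ with $\rho=r/\tau_j$, the support of $V$ lies within $\rho^{20}$ of a minimal graph. The $l$-th derivatives of this graph differ from those of $\Gamma_{j-1}$ by at most $\rho^{18-l}$, for $l\le12$.*

After a large dilation, $(*)_0$ holds and all charts have small size. Assume $(*)_j$, and write $\tau=\tau_j$ and $R=R_j$.

*The center manifold.* Cover $\{0<r\le R\}$ by discs $Q$ of radius $\rho_Q=r/\tau$, with bounded overlap of the discs $100Q$. The varifold is two-sheeted over them, by Lemma 2.2 and its closeness to minimal graphs at all larger scales. Let $E_Q$ be the least distance of $\operatorname{spt}V$ from a minimal graph over $60Q$. Let $E_Q^*$ be the largest $E_{Q'}$ among the discs $Q'$ near $100Q$.

Apply Lemma 4.2 at scale $10\rho_Q$. Glue the resulting graphs to each other, and to $\Gamma_{j-1}$ at the outer edge, by a partition of unity. This defines $\Gamma_j$, with the asserted $C^{12}$ bound. Away from the outer edge, its Fermi chart satisfies, over $4Q$,
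$$|z|\le CE^*_Q\le C\rho_Q^{20},\qquad |H|+\rho_Q|DH|\le C\rho_Q^{-3}(E_Q^*)^2 .\tag{4.2}$$

Let $\omega=\tau(r-\log r)$ and $m=e^{2\omega}$. Then $\Delta\omega=\tau/r$, and $m$ varies by a bounded factor on each $100Q$. Put
$$Z=\sum_Qm(Q)\,\rho_Q^2E_Q^2 .$$
This sum and all integrals below converge at $r=0$, by the hypothesis of the theorem. We cut off all test fields in a layer of width $CR/\tau$ at $r=R$. We denote by $B$ any term bounded by $\tau^Cm(R)$, which includes all contributions of this layer.

Solving the Dirichlet problem with the boundary values of $\Gamma_j$, and using (A.5), we get
$$\rho_Q^2E_Q^2\le C\int_{100Q}z^2\,dV+C\rho_Q^6\sup_{100Q}\big(|H|+\rho_Q|DH|\big)^2 .$$
By (4.2), the last term can be absorbed after summation. Hence
$$Z\le C\int mz^2\,dV+B .\tag{4.3}$$

*Three variations.* Let $v$ be the horizontal part of $\nabla z$, with radial and angular components $v_r$ and $v_\theta$. Let $\Omega$ be the gradient of $\omega$ on $\Gamma_j$. We use the vector fields
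$$\Big(\int_r^Rm(t)\,\frac{dt}t\Big)\zeta,\qquad mz\,\partial_z,\qquad mz^2\,\Omega .$$
By Appendix A and (4.2), their first variations show that each of
$$\int m(v_r^2-v_\theta^2)\,dV,\qquad\int m\big(|v|^2+2z\langle v,\Omega\rangle\big)\,dV,\qquad\int m\big(2z\langle v,\Omega\rangle+2z^2|\Omega|^2+z^2\Delta_{\Gamma_j}\omega\big)\,dV$$
is at most $C\int m\,d\mathfrak e+CZ+B$ in absolute value. In the third identity the error is $O\big(m\rho^{-2}z^2(q+|z|)\big)$, which is admissible because $|z|\le C\rho^{20}$. Put $f=v_r-|\Omega|z$. Adding the three identities gives
$$\int m\Big(f^2+\frac\tau rz^2\Big)dV\le C\int m\,d\mathfrak e+CZ+B .\tag{4.4}$$

*Absorbing the necks.* Rescale $Q$ to the unit disc, with the $y$-axis radial at its center. The radial direction varies by $O(1/\tau)$ on $4Q$. So Proposition 4.1 applies with
$$\kappa=\rho_Q,\qquad\Lambda=CE_Q^*/\rho_Q,\qquad F=C(f^2+q^2).$$
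Summing over $Q$, we obtain
$$\int m\,d\mathfrak e\le C\eta\Big(\int mf^2\,dV+\int m\,d\mathfrak e\Big)+CZ+B .$$
Choose $\eta$ small and then $\tau_0$ large. Together with (4.3) and (4.4), this gives $Z\le B$.

Since $m(R)/m(r)\le(r/R)^\tau$, it follows that
$$E_Q\le\tau^Cr^{-1}(r/R)^{\tau/2}\le(r/100\tau)^{20}\qquad\text{for }r\le R(1-\tau^{-1/2}).$$
Nearly optimal graphs lie within $C\rho^{20}$ of the graphs of Lemma 4.2. Interior estimates now give $(*)_{j+1}$.

The graphs $\Gamma_j$ converge in $C^{12}$, and the limit contains $\operatorname{spt}V$ near $p$. The constancy theorem completes the proof. ∎

## 5. Necks along a crossing

We now prove Theorem 3.3. Near $\zeta_0$, take a real multiple $\xi=x+iy$ of $\zeta^\alpha-\zeta_0^\alpha$ as horizontal coordinate. Dilate by a fixed factor, and multiply $\lambda$ by $\alpha$. Then over $D_4$ the support of $V$ lies within $o(\lambda)$ of
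$$\mathbf C=\{z=\pm\lambda x\}.$$
The metric converges to $e^{2\phi}|d\xi|^2+dz^2$ for a fixed function $\phi$, which is zero if $\alpha=1$.

In this section, $o(\cdot)$ refers to $s\to0$ and is uniform in the other variables. Along sequences we distinguish the *flat case* $\lambda\to0$ from the *steep case* $\lambda\to\lambda_\infty>0$. The steep case occurs only if $\alpha=1$.

### 5.1. Comparison with two minimal graphs

A *pair* at $(y,\rho)$ consists of two minimal graphs $z=\lambda(\pm x+f^\pm)$, with $|Df^\pm|\le\frac1{10}$, over a disc of radius $\rho$. They must meet over its center $x_0+iy$, where $|x_0|\le1$. The pair has *width at most $d$* if, over this disc, $\operatorname{spt}V$ lies within vertical distance $\lambda d$ of the graphs.

Let $d(y,\rho)$ be the infimum of the widths. It is nondecreasing in $\rho$. Solving the Dirichlet problem with data $\pm\lambda x$ shows that $d(y,1)=o(1)$ for $|y|\le2$. Choose $\sigma\to0$ with $d(y,1)=o(\sigma)$, and set
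$$\rho(y)=\sup\{\rho\le1:d(y,\rho)>\sigma\rho^{20}\},\qquad d(y)=\sigma\rho(y)^{20},$$
with $\sup\emptyset=0$. Then $\rho(y)=o(1)$. If $\rho(y)>0$, then
$$d(y,\rho(y))\ge d(y),\qquad d(y,100\rho(y))\le Cd(y).\tag{5.1}$$

A pair is mapped onto $\mathbf C$ by the *straightening*
$$(x,y,z)\mapsto\big(x+\tfrac12(f^+-f^-),\ y,\ z-\tfrac\lambda2(f^++f^-)\big).$$
The *normalized chart* at a point of the axis and at scale $t$ is obtained as follows. Straighten, move the point to the origin, and dilate by $1/t$. Then multiply the metric by a constant and apply a linear map fixing the axis, so that the metric is Euclidean at the origin and the cross is again symmetric. This changes $\lambda$ by a bounded factor. By Lemma 5.1(1) below, these maps mix $z$ with $x,y$ only through coefficients $o(\lambda)$.

**Lemma 5.1.** *Let $\rho>\rho(y)$, and take a pair at $(y,\rho)$ of width at most $d\le2\sigma\rho^{20}$. The following hold on the disc of radius $\rho/2$, with a fixed constant $K$.*

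1. *$\|f^\pm\|_{C^{12}}=o(1)$.*
2. *After straightening, $V$ is, over $|x|\ge Kd$, the sum of two graphs $z=\pm\lambda x+u^\pm$, with $|D^ju^\pm|\le C\lambda d|x|^{-j}$ for $j\le2$.*
3. *Over a disc of radius $2Kd$ centered on the axis, $\int q\,dV+\int|n-2|\le C\lambda^2d^2$. In the flat case, $\int q^2\,dV+\int|n-2|=o(\lambda^2d^2)$.*

*Parts (2) and (3) also hold, suitably rescaled, in normalized charts.*

We call the graphs in (2) the *wings*, and the region $|x|<Kd$ the *core*. We set $u^\pm=0$ in the core.

*Proof.* We descend through dyadic scales, starting from Proposition 3.2(3). Pairs at successive scales approximate the same wings. So they differ by $O(\sigma\rho^{20})$ in terms of $f^\pm$, and their difference solves a linear elliptic equation. Summing the interior estimates gives (1).

Consider a ball of radius $c\lambda|x|$ centered on one of the graphs, where $|x|\ge Kd/2$. In it $V$ is close to a plane, with an integer multiplicity which is locally constant. By the preceding scale, this multiplicity is one. Allard's theorem and Schauder estimates give (2).

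Over the disc in (3), the original Fermi coordinate $z$ has oscillation $O(\lambda d)$. The bounds follow from Caccioppoli's inequality, Lemma 2.2 and Proposition 2.3(2). In the steep case they follow directly from the mass bound. ∎

Work in a normalized chart at scale $t$, with $\delta=d/t$ small. Here we use Euclidean areas and normals. For a function $F$ of a point and a tangent plane, supported over $D_8$, put
$$\mathcal D(F)=\int F\,dV-\int_{\mathbf C}F,\qquad\|F\|=\|F\|_{C^4}+\lambda^{-1}\big\|(\partial_zF,\partial_NF)|_{z=0,\,N=e_z}\big\|_{C^3}.$$
Call $F$ *null* if, along $\{z=0,\ N=e_z\}$, it agrees to second order with some function $a(x,y)|N_z|$. Let $\mathcal E^\pm(F)$ be the Euler–Lagrange expression of $\int F$, viewed as a functional of graphs, at $z=\pm\lambda x$.

**Lemma 5.2.**

1. *$|\mathcal D(F)|\le C\lambda^2\delta\|F\|$.*
2. *In the flat case, $\mathcal D(F)=o(\lambda^2\delta)\|F\|$ if $F$ is null.*
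3. *If $F$ vanishes at all points of the axis, then $\mathcal D(F)=\sum_\pm\int u^\pm\mathcal E^\pm(F)\,dx\,dy+O(\lambda^2\delta^{3/2}\|F\|)$.*

*Proof.* Let $\|F\|=1$. In the core, $F=F(x,y,0,e_z)|N_z|+O(\lambda^2+q)$. By Lemma 5.1(3), the core contributes $O(\lambda^2\delta)$.

On the wings, expand in $(u,Du)$. The linear terms have coefficients $O(\lambda)$ in $C^1$. After integration by parts they contribute $O(\lambda^2\delta)$, including the boundary terms at $|x|=K\delta$. The remainder is at most $C\int\lambda^2\delta^2x^{-2}\le C\lambda^2\delta$. This proves (1).

For (2), $\mathcal D(a|N_z|)=\int a(n-2)=o(\lambda^2\delta)$. The rest of $F$ is $O(|z|^3+q^{3/2})$. It contributes $o(\lambda^2\delta)$ in the core, by Lemma 5.1(3), and $O(\lambda^3\delta)$ on the wings.

In (3), the core and boundary terms gain a factor $\delta$. The remainder on the wings is at most
$$C\int\big(|x||Du|^2+|u||Du|+u^2\big)\le C\lambda^2\delta^2|\log\delta| .$$
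This proves (3). ∎

The Riemannian area integrand in the chart is $1+t(J_0+J_1)$. Here
$$1+tJ_0=\big(e^{4\varphi}(1-q)+e^{2\varphi}q\big)^{1/2},\qquad\varphi=\phi-\phi(0)=O(t),$$
comes from the limit metric. Thus $J_0$ is bounded and null, and $J_0=0$ in the steep case. Moreover $\|J_1\|=o(1)$, also with one more derivative. Indeed, in a minimal Fermi chart the derivatives of the area integrand in $z$ and $N$ vanish along the base, and our changes of coordinates alter them by $o(\lambda)$.

Both $V$ and $\mathbf C$ are stationary for this integrand. Let $Y$ be a vector field with bounded derivatives which is symmetric under $z\mapsto-z$ up to $O(\lambda)$. Apply Lemma 5.2(1) to the first variations of $J_0$ and $J_1$. We get
$$\mathcal D(\operatorname{div}_SY)=O(t\lambda^2\delta),\tag{5.2}$$
where $\operatorname{div}_S$ is the Euclidean tangential divergence. If the flow of $Y$ preserves the plane $z=0$ and maps vertical lines to vertical lines, then the first variation of $J_0$ is null. For such fields,
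$$\mathcal D(\operatorname{div}_SY)=o(t\lambda^2\delta).\tag{5.3}$$

### 5.2. Averages of the height and of the tilt

Fix nonnegative $\beta,\chi\in C_c^\infty(-1,1)$, with $\int\beta=1$, $\beta(0)>0$, and $\chi=1$ near $0$. In straightened coordinates, using the Riemannian area and normal, define the *tension*
$$T(y_0,t)=\frac1t\int\beta\Big(\frac{y-y_0}t\Big)\chi\Big(\frac xt\Big)\frac{\langle N,\partial_y\rangle^2}{|\partial_y|^2}\,dV .$$
Let $I^\pm(y_0,t)$ be the $\psi$-average of $u^\pm$ over the plane $z=\pm\lambda x$, in the normalized chart at $(y_0,t)$, multiplied by $t$. These averages play the role of the averaged heights in [WZ]. The near constancy of $T$ below is analogous to that of Lin's defect measures [Lin].

**Proposition 5.3.** *Suppose that Lemma 5.1 holds on a disc of radius $Ct$ about the axis point $y_0$, and that $d/t$ is small. If $|y_1-y_0|\le t$ and $t/2\le t_1\le t$, then $T(y_0,t)\le C\lambda^2d$ and*
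$$|T(y_0,t)-T(y_1,t_1)|\le\lambda^2d\big(C\sqrt{d/t}+o(t)\big),\tag{5.4}$$
$$|I^\pm(y_0,t)-I^\pm(y_0,t_1)|\le C\lambda d\big(\sqrt{d/t}+t\big).\tag{5.5}$$
*Passing to another pair of width at most $d$ changes $T(y_0,t)$ by at most $C\lambda^2d\sqrt{d/t}$.*

*Proof.* The bound on $T$ follows from Lemma 5.1.

Pass to the normalized chart. On the axis, the difference of the two weights in (5.4) has integral zero. So it equals $\vartheta'$ for a compactly supported function $\vartheta(y)$. The field
$$Y=\chi(x)\big(\vartheta\,\partial_y-\vartheta'(x\partial_x+z\partial_z)\big)$$
is tangent to $\mathbf C$, and
$$\operatorname{div}_SY=-2\chi\vartheta'N_y^2+\chi\vartheta''N_y(xN_x+zN_z)+(\text{terms containing }\chi').\tag{5.6}$$
For any field, the linearization of mean curvature gives $\mathcal E^\pm(\operatorname{div}_SY)=-\Delta^\pm(Y\cdot n^\pm)$. Here $n^\pm$ and $\Delta^\pm$ are the normals and Laplacians of the two planes. This expression vanishes for our $Y$. Likewise $\mathcal E^\pm$ vanishes on multiples of $N_y^2$.

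Add to $\operatorname{div}_SY$ twice the difference of the weights times $N_y^2$. The sum vanishes on the axis. So Lemma 5.2(3) and (5.3) give (5.4) with the Euclidean integrand $N_y^2$. The Riemannian integrand is $N_y^2(1+O(tq)+o(t))$, by conformal invariance of the Dirichlet integral, and the term $O(tq)$ is absent in the steep case. By Lemma 5.1, the difference is admissible.

For (5.5), choose a compactly supported radial function $f(|p|)$ whose planar Laplacian is the difference of the two averaging kernels. Let $e$ be a unit vector orthogonal to the axis and tangent to the plane $z=\mp\lambda x$. Put
$$Y=fe-(p\cdot e)f_y\,\partial_y .$$
Its differential is antisymmetric on the axis, so $\operatorname{div}_SY$ vanishes there. Also $Y\cdot n^\mp=0$, while $Y\cdot n^\pm$ is $f$ times a constant comparable to $\lambda$. Lemma 5.2(3) and (5.2) give (5.5).

Finally, two pairs satisfy $|Df^\pm-D\tilde f^\pm|\le Cd/t$. So the weights differ by $O(d/t)$, and the functions $\langle N,\partial_y\rangle$ differ by $O\big((\lambda+\sqrt q)\,d/t\big)$. The last assertion follows from Cauchy–Schwarz. ∎

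### 5.3. Conservation of tension

If $\rho=\rho(y)>0$, fix a pair at $(y,100\rho)$ of width at most $Cd$, where $d=d(y)$. Put $T(y)=T(y,\rho)$. Summing (5.4) over dyadic scales gives, for $|y'-y|\le10\rho$ and large fixed $L$,
$$|T(y)-T(y',Ld)|\le\big(CL^{-1/2}+o(1)\big)\lambda^2d .\tag{5.7}$$

Along a sequence $s\to0$, consider the normalized charts at $(y',d)$. We obtain a *core limit* as follows.

In the steep case, $V$ converges to a cycle mod 2 in $\mathbb R^3$, at bounded distance from $\mathbf C$ and with wings of multiplicity one. By (5.7), its tension at infinity, $\lim_{L\to\infty}T(0,L)$, equals $\lim T(y)/d$.

In the flat case, apply Proposition 2.4 with $\epsilon=\lambda$, starting from the Fermi chart of one graph of the pair. This chart has size at most a power of $\lambda$. Relative to $\mathbf C$, the wings show that the mean height is bounded, hence constant. They also show that $w-|x|$ is bounded. So $(\partial w)^2$ is constant, and
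$$w=|x-x_0|+b,\qquad b\ge0 .$$
By Proposition 2.4(2), $\lambda^{-2}\Pi_\#(N_y^2V)$ converges to $\frac12(\Delta w^2-2)$. This is $2b$ times length measure on the line $x=x_0$. Let $G$ be the vertical gap $2b$ between the two creases, converted back to a length in the ambient metric. Undoing the normalization in (5.7), we find
$$T(y)/\lambda=G+o(\lambda d).\tag{5.8}$$

In either case, $T(y)=o(\lambda^2d)$ if and only if the core limit is a translate of the cross. In the steep case this is Lemma B.1. When this happens, $V$ lies within $o(\lambda d)$ of that translate on every ball of radius $Ld$. In the flat case the last statement uses Propositions 2.4(1) and 2.5.

**Proposition 5.4.** *There is $c>0$ such that $T(y)\ge c\lambda^2d(y)$ whenever $s$ is small and $\rho(y)>0$.*

*Proof.* Suppose that $T(y)=o(\lambda^2d)$ along a sequence. At scale $\rho=\rho(y)$, the functions $u^\pm/\lambda d$ converge away from the axis to bounded harmonic functions $U^\pm$ on the two planes.

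Take axis points $y'$ which converge at this scale to a point $y_*$. The core limit at $y'$ is a translate $z=\pm\lambda x+\lambda d\,c^\pm$ of the cross. Hence
$$I^\pm(y',Ld)/\lambda d=c^\pm+O(1/L)+o(1).$$
Sum (5.5) over dyadic scales, and let $L\to\infty$. We find that $c^\pm$ is the $\psi_t$-average of $U^\pm$ about $y_*$, for every small $t$. In particular, $c^\pm$ depends only on $y_*$, and it does so smoothly.

Since the points $y'$ were arbitrary, $u^\pm/\lambda d-c^\pm\to0$ uniformly on the edges $|x|=Kd$. By the boundary Hölder estimate for uniformly elliptic equations, $u^\pm/\lambda d$ converges uniformly on the whole wings. Moreover $U^\pm$ takes the boundary values $c^\pm$ from both sides.

Thus $U^\pm$ is continuous, and smooth up to the axis from each side. Its averages about axis points do not depend on $t$, so its normal derivative has no jump. Hence $U^\pm$ is harmonic across the axis.

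On a disc of radius $2\rho$, perturb the boundary values of the pair by $\lambda d\,U^\pm$, and solve the minimal surface equation. The new pair is within $o(\lambda d)$ of $V$, both on the wings and in the core. So $d(y,\rho)=o(d)$, contrary to (5.1). ∎

**Proposition 5.5.** *For small $s$, either $\rho(y)=0$ for all $|y|\le1$, or $\rho(y)>0$ and $T(y)=(1+o(1))T(0)$ for all $|y|\le1$.*

*Proof.* Let $\rho(y)>0$ and $|y'-y|\le\rho(y)$. Suppose that $\rho(y')<\eta\rho(y)$, where $\eta$ is small and fixed. Then a pair at $(y',100\eta\rho(y))$ gives
$$T(y',\eta\rho(y))\le C\eta^{20}\lambda^2d(y).$$
This contradicts Propositions 5.3 and 5.4. Exchanging $y$ and $y'$ if $\rho(y')>\rho(y)$, we see that $\rho(y')$ and $\rho(y)$ are comparable.

Since $\sqrt{d(y)/\rho(y)}=o(\rho(y))$, the same two propositions give
$$T(y')=\big(1+o(\rho(y))\big)T(y).$$
Now move along the axis in steps of length $\rho(y)$. Over a bounded distance, $T$ changes by a factor $1+o(1)$. As $T(y)$ is comparable to $\lambda^2\sigma\rho(y)^{20}$, the steps remain comparable to the first one. So they cover $[-1,1]$. ∎

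*Proof of Theorem 3.3.* Let $\mathbf t(s)$ be the largest value of $T(0)/\lambda$ among the rays at scale $s$, expressed as a length in the original metric. A ray with $\rho\equiv0$ contributes zero. Since $T\le C\lambda^2d$, we have $\mathbf t(s)\le Cs$.

Fix $\theta<1$ so that $\theta\zeta_0$ corresponds to a point $y_1$ with $|y_1|<1$. We claim that
$$\mathbf t(\theta s)\ge(1-o(1))\,\mathbf t(s).\tag{5.9}$$

Take a sequence $s\to0$ with $\mathbf t(s)>0$, and a ray attaining the maximum. By Proposition 5.5, $T(y_1)=(1+o(1))T(0)$. A point of the core at $y_1$ also lies in the chart of a ray at scale $\theta s$, with coordinate $\tilde y=o(1)$. Let $d=d(y_1)$, and let $\tilde d\ge0$ be the corresponding quantity at $\tilde y$, in the same units. The two crossing points are within $C(d+\tilde d)$ of each other.

Suppose that $\tilde d=o(d)$. Then at each scale $Ld$ the second chart provides a pair of width at most $C\tilde d+C(Ld)^{20}=o(d)$. The core limit at $y_1$ would be a cross, contrary to Proposition 5.4. By symmetry, $d$ and $\tilde d$ are comparable.

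So the two charts have the same core limit, up to normalization. In the flat case, (5.8) shows that both values of $T/\lambda$ are asymptotic to the same gap. In the steep case, the slopes agree asymptotically, and both tensions are asymptotic to the tension at infinity of the same varifold. This proves (5.9).

If $\mathbf t(s)>0$ for one sufficiently small $s$, then (5.9) gives $\mathbf t(\theta^js)\ge\theta^{j/2}\mathbf t(s)$ for all $j$. This contradicts $\mathbf t(\theta^js)\le C\theta^js$. Hence $\rho(y)=0$ for $|y|\le1$, on every ray and at every small scale.

Lemma 5.1 then applies at all scales. The wings extend up to a Lipschitz curve $x=x_0(y)$, and along it opposite wings have the same values and first derivatives. So they join to form two $C^1$ graphs which are minimal off that curve. These are weak solutions of the minimal surface equation, hence smooth. ∎

## Appendix A. First variation in Fermi coordinates

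Let $\Delta_Vf$ be the trace of the Hessian of $f$ on the tangent plane of $V$. Stationarity gives $\int\nabla f\cdot\nabla f'\,dV=-\int f'\Delta_Vf\,dV$ for compactly supported $f'$.

In a Fermi chart with $\kappa(1+|z|)$ small, the metric is $g_z+dz^2$, with $g_z=g_0+O(\kappa|z|)$. The area factor of the level sets is $j=1+O(|Hz|+\kappa^2z^2)$. Since the Hessian of $z$ is $\frac12\partial_zg_z$,
$$\Delta_Vz=O(|H|+\kappa^2|z|+\kappa q).\tag{A.1}$$
In a minimal chart, more precisely, $\Delta_Vz=-\big(|A_\Gamma|^2+\operatorname{Ric}(\partial_z,\partial_z)\big)z+O(z^2+q)$. For a function $f(\zeta)$,
$$\Delta_Vf=e^{-2\phi}\Delta f+O\big((q+\kappa|z|)|D^2f|+\kappa(\sqrt q+\kappa|z|)|Df|\big).\tag{A.2}$$

Regard a horizontal field $X(\zeta)$ as a complex function. Its tangential divergence is $\operatorname{div}_\Gamma X+X(\log j)-\frac12(L_Xg_z)(N,N)$. Separate the trace of $L_Xg_0$, and use $1-q/2=\sqrt{1-q}+O(q^2)$. The tangential divergence then equals
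$$\frac{\sqrt{1-q}}j\operatorname{div}_\Gamma X-\operatorname{Re}(\nu^2\bar\partial X)+O\big((q^2+\kappa^2z^2+|Hz|)(|DX|+\kappa|X|)+|z||DH||X|\big).\tag{A.3}$$
The error is linear in $(X,DX)$. The factor $\sqrt{1-q}/j$ is the Jacobian of $\Pi$, and $\int_\Gamma\operatorname{div}_\Gamma X=0$ for compactly supported $X$. So the first term integrates to $\int_\Gamma(n-2)\operatorname{div}_\Gamma X$. Using both $X$ and $iX$, we get
$$\Big|\int\nu^2\,\bar\partial X\,dV\Big|\le C\int(|DX|+\kappa|X|)\,d\mathfrak e+C\int|z||DH||X|\,dV .\tag{A.4}$$

Finally, (A.1) gives $\Delta_Vz^2\ge q-C(z^2+H^2)$. Caccioppoli's inequality and the mean value inequality yield, for two-sheeted $V$,
$$\int_{D_1}q\,dV+\sup_{D_1}z^2\le C\int_{D_2}z^2\,dV+C\sup_{D_2}H^2 .\tag{A.5}$$
The same holds for any two concentric discs, with a constant depending on their radii.

## Appendix B. Crossings with zero tension

The following lemma is also a consequence of Bi's classification [Bi]. We give a direct proof.

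**Lemma B.1.** *Let $W$ be a stationary integral varifold in $\mathbb R^3$ which is a cycle mod $2$. Suppose that it lies at bounded distance from $\mathbf C$, with wings of multiplicity one. If $T(0,t)\to0$ as $t\to\infty$, then $W$ is a translate of $\mathbf C$.*

*Proof.* First suppose that $N_y=0$. Then $W$ is a cylinder over a stationary integral network with four ends and even valences. By monotonicity, the network is a cone or has no vertices. Its ends are parallel to those of $\mathbf C$, so it consists of two crossing lines.

In general, Proposition 5.3 holds at all large scales, without the error terms that come from the metric. Summing (5.4) from infinity gives
$$m(t):=\int_{B_t}N_y^2\,dW\le C\sqrt t .$$
By (5.5), the averages $I^\pm(y,t)$ converge as $t\to\infty$, uniformly in $y$. The limits are constants, because $|\partial_yI^\pm|\le C/t$. Translate $W$ so that they vanish.

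By the bound on $m$, there is a set of $y\in\mathbb R$, of density one at infinity, for which the integral of $N_y^2$ over the ball of radius $|y|^{1/8}$ about $(0,y,0)$ is at most $|y|^{-1/8}$. Along this set, the translates of $W$ converge to cylinders, hence to translates of $\mathbf C$. The averages show that each limit is $\mathbf C$ itself. So, for each large $L$, $u^\pm\to0$ on the lines $|x|=L$ along a set of density one.

On the wings, $\Delta^\pm u^\pm=O(|x|^{-3})$. Thus $u^\pm$ differs by $O(1/L)$ from the Poisson integral of its values on $|x|=L$. It follows that $u^\pm(t\,\cdot)\to0$ smoothly away from the axis as $t\to\infty$. The function $xN_x+zN_z$ is bounded on $W$, so its square has integral $o(t^2)$ over $B_t$.

Now integrate (5.6) at scale $t$. The terms containing $\chi'$ are supported on the wings. Since $Y$ is tangent to $\mathbf C$, their integral is quadratic in $u^\pm$. Therefore, given $\eta>0$, we have for all large $t$
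$$t\,|T(0,t)-T(0,2t)|\le C\big(\eta\sqrt{m(Ct)}+\eta^2\big).$$
Summing from infinity gives
$$m(t)\le C\sum_{j\ge0}2^{-j}\Big(\eta\sqrt{m(C2^jt)}+\eta^2\Big).$$
For large $t_0$, the finite number $M=\sup_{t\ge1}t^{-1/2}m(tt_0)$ thus satisfies $M\le C(\eta\sqrt M+\eta^2)$. Hence $m(t_0)\le C\eta^2$. Since $m$ is nondecreasing and $\eta$ is arbitrary, $N_y=0$. ∎

## References

[All] W. K. Allard, *On the first variation of a varifold*, Ann. of Math. 95 (1972).

[AA] W. K. Allard and F. J. Almgren, *The structure of stationary one dimensional varifolds with positive density*, Invent. Math. 34 (1976).

[BK] S. Becker-Kahn, *Transverse singularities of minimal two-valued graphs in arbitrary codimension*, J. Differential Geom. 107 (2017).

[BMW] S. Becker-Kahn, P. Minter and N. Wickramasekera, *On the nature of stationary integral varifolds near multiplicity 2 planes*, preprint (2025).

[Bi] Y. Bi, *Minimal surfaces with density two at infinity*, arXiv:2611.08212.

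[CS] H. I. Choi and R. Schoen, *The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature*, Invent. Math. 81 (1985).

[CM] T. H. Colding and W. P. Minicozzi II, *Minimal annuli with and without slits*, J. Symplectic Geom. 1 (2002).

[DHLS] C. De Lellis, J. Hirsch, Z. Lihn and L. Spolaor, *Stationary varifolds with singularities II*, arXiv:2609.20647.

[DS] C. De Lellis and E. Spadaro, *Regularity of area minimizing currents II: center manifold*, Ann. of Math. 183 (2016).

[De] J.-M. Delort, *Existence de nappes de tourbillon en dimension deux*, J. Amer. Math. Soc. 4 (1991).

[GL] R. Gulliver and H. B. Lawson, *The structure of stable minimal hypersurfaces near a singularity*, Proc. Sympos. Pure Math. 44 (1986).

[KMW] B. Krummel, P. Minter and N. Wickramasekera, *A branch set stratification for stationary varifolds with epsilon-regularity*, arXiv:2606.01511.

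[Lin] F.-H. Lin, *Gradient estimates and blow-up analysis for stationary harmonic maps*, Ann. of Math. 149 (1999).

[MPR] W. H. Meeks III, J. Pérez and A. Ros, *Local removable singularity theorems for minimal laminations*, J. Differential Geom. 103 (2016).

[MW] W. H. Meeks III and M. Wolf, *Minimal surfaces with the area growth of two planes: the case of infinite symmetry*, J. Amer. Math. Soc. 20 (2007); see Conjecture 4 in arXiv:math/0501110.

[OA] OpenAI, *Almost-everywhere regularity of stationary integral varifolds*, preprint (2026), github.com/openai/math.

[SU] J. Sacks and K. Uhlenbeck, *The existence of minimal immersions of 2-spheres*, Ann. of Math. 113 (1981).

[Si] L. Simon, *Cylindrical tangent cones and the singular set of minimal submanifolds*, J. Differential Geom. 38 (1993).

[Tr] M. Traizet, *A balancing condition for weak limits of families of minimal surfaces*, Comment. Math. Helv. 79 (2004).

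[WZ] Z. Wang and X. Zhou, *Min-max minimal hypersurfaces with higher multiplicity*, arXiv preprint (2022).

[Wh] B. White, *Currents and flat chains associated to varifolds, with an application to mean curvature flow*, Duke Math. J. 148 (2009).
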